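\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Poly}{\mathsf{Poly}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\CAlg}{\mathsf{CAlg}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\CoEnd}{\mathsf{CoEnd}}
\newcommand{\com}{\mathsf{com}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\Id}{\mathsf{Id}}
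\DeclareMathOperator*{\colim}{colim}

\title{Tannaka duality for Goodwillie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The polynomial functors from a pointed $\infty$-category $\C$ to spectra form a stable symmetric monoidal category. We prove that this category determines the $p$-adic Goodwillie tower of $\C$ at every prime. We assume a connectivity and finiteness condition which holds for spaces, spectra, and algebras over connective operads of finite type. Under the same condition we classify Malin's differentially $1$-semiadditive categories: their $p$-adic Goodwillie towers correspond bijectively to an explicit class of differential graded operads over $\overline{\mathbb F}_p$, taken up to suspension. In particular, the chains on the derivatives of the identity are a complete invariant of such a tower, although the relevant Tate constructions do not vanish. This gives a $p$-adic answer to Malin's question of which operads occur.
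\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A functor from a pointed compactly generated $\infty$-category $\C$ to spectra is \emph{polynomial} if it preserves filtered colimits and is $n$-excisive for some $n$. The pointwise smash product makes these functors into a stable symmetric monoidal category $\Poly(\C,\Sp)$. The category $\C$ also has a Goodwillie tower of its own,
\[\cdots\to P_3\C\to P_2\C\to P_1\C=\Sp(\C),\]
constructed by Heuts \cite{Heuts}. This tower determines $\Poly(\C,\Sp)$. We ask whether the tower can be recovered from that stable category, or even from the operad $\partial_*\Id_\C$. Three cases frame the problem.
\begin{enumerate}
\item If the Tate constructions of the symmetric groups vanish in $\Sp(\C)$, then the operad determines the tower \cite[Introduction]{Heuts}.
\item Pointed spaces and spectral Lie algebras have the same operad and different towers. In general, Heuts's classification requires an infinite sequence of Tate diagonals, each defined in terms of the earlier ones.
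\item Malin \cite{Malin} calls $\C$ \emph{differentially $1$-semiadditive} if the duals of the derivatives of the functors $\Sigma^\infty\Map(c,-)$ have Tate vanishing, even after smashing with any other Borel spectrum. Spaces are an example. Extending work of Arone--Ching \cite{AC}, he shows that these are the categories whose polynomial functors are classified by divided power right modules. He asks which operads arise from them \cite[Question 4.2.19]{Malin}.
\end{enumerate}
Our approach is to regard an object of $\C$ as a fiber functor on its polynomial functors. Over $\overline{\mathbb F}_p$, the transformations between fiber functors can be computed with Mandell's $p$-adic homotopy theory.

\subsection{Main results}
Fix a prime $p$ and put $k=\overline{\mathbb F}_p$. A compact object $c\in\C$ is \emph{torsion} if the identity of $\Sigma^\infty c$ is killed by a power of $p$. Let $\Gamma_p\C$ be the $\Ind$-completion of the torsion compact objects. The \emph{$p$-adic Goodwillie tower} of $\C$ is the tower $\{P_n\Gamma_p\C\}$. When $\Sp(\C)\simeq\Sp$, its first stage is the category of $p$-complete spectra.

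We call $\C$ \emph{analytic} if, roughly, its derivatives have finite type and their connectivity drops at most linearly (Definition \ref{def:analytic}). Spaces, spectra, and algebras over connective operads of finite type are analytic.

Malin shows that a symmetric monoidal equivalence of polynomial functor categories preserves the operad up to a twist. He also shows that it detects equivalences between categories of algebras over reduced, levelwise dualizable operads \cite[\S4.3]{Malin}. Our first result is that it preserves the entire $p$-adic tower.

\begin{thm}\label{thm:A}
Let $\C$ and $\D$ be analytic. If there is a symmetric monoidal equivalence
\[\Poly(\C,\Sp)\simeq\Poly(\D,\Sp),\]
then the $p$-adic Goodwillie towers of $\C$ and $\D$ are equivalent.
\end{thm}

For example, suppose an analytic category is differentially algebraic in the sense of \cite[Definition 4.4.1]{Malin}, by way of a connective operad $O$ of finite type. Then it has the same $p$-adic tower as $\Alg_O$.

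For differentially $1$-semiadditive categories, the invariant can be reduced to an operad in chain complexes. A complex of $k[G]$-modules is \emph{$G$-finite} if it lies in the thick subcategory generated by $k[G]$. A map of $k[C_p]$-complexes is a \emph{Tate equivalence} if its cofiber is $C_p$-finite.

\begin{definition}\label{def:perfect}
Let $K$ be a reduced operad in $\Mod_k$ whose terms have finite-dimensional homology. We say $K$ is \emph{perfect} if the following conditions hold.
\begin{enumerate}
\item For every nonempty finite set $S$, both composition maps
\[K(S)\otimes K(C_p)^{\otimes S}\xrightarrow{\ \alpha_S\ }K(S\times C_p)\xleftarrow{\ \beta_S\ }K(C_p)\otimes K(S)^{\otimes C_p}\]
are Tate equivalences, where $C_p$ acts on itself by translation.
\item After an operadic suspension or desuspension of $K$, there are an operad map $\epsilon:K\to\com$ and a number $\lambda\geq0$ with the following property. For each $n\geq1$, the bar construction $B(\com,K,1)(n)$ is $\Sigma_n$-finite and has no homology above degree $\lambda(n-1)$.
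\end{enumerate}
\end{definition}

Definition \ref{def:dsa} gives the $p$-adic form of differential $1$-semiadditivity; it includes analyticity. Such a category $\C$ has an operad $K_\C$ in $\Mod_k$, defined up to suspension. When $\Sp(\C)\simeq\Sp$, it is the coendomorphism operad of $k\otimes\Sigma^\infty$.

\begin{thm}\label{thm:B}
The assignment $\C\mapsto K_\C$ induces a bijection between
\begin{itemize}
\item equivalence classes of $p$-adic Goodwillie towers of categories which are differentially $1$-semiadditive at $p$, and
\item perfect operads over $\overline{\mathbb F}_p$, up to equivalence and operadic suspension.
\end{itemize}
\end{thm}

The operad of pointed spaces is $\com$. For this operad, the category we construct is part of Mandell's model of $p$-adic homotopy theory. One can read Theorem \ref{thm:B} as a version of his theorem in which homotopy theories take the place of spaces. In Malin's setting it has the following form.

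\begin{cor}\label{cor:C}
Let $\C$ and $\D$ have stabilization $\Sp$ and be differentially dualizable and differentially $1$-semiadditive. Assume that for both, $\partial_n(\Sigma^\infty\Omega^\infty)$ is $(-\rho(n-1))$-connective for some $\rho$. Then their $p$-adic Goodwillie towers are equivalent if and only if the operads $k\otimes\partial_*\Id_\C$ and $k\otimes\partial_*\Id_\D$ are equivalent up to suspension.
\end{cor}

These results have two limitations. They concern one prime at a time and assume analyticity. Also, Theorem \ref{thm:B} identifies the chain operads that occur, rather than the spectral operads.

\subsection{Acknowledgments}
The main outside input is Mandell's theorem \cite{Mandell}. The algebra $\cO(x,y)$ below is the derived version of the scheme of morphisms between fiber functors in classical Tannaka duality \cite{DM}. The relation between the Tate diagonal and Steenrod operations comes from Nikolaus--Scholze \cite[\S IV.1]{NS}. The resulting Frobenius on coalgebras, and its role in Mandell's theorem, are ideas of Nikolaus and Yuan; see \cite{Yuan,Nikolaus}. The use of $\CoEnd(\Sigma^\infty)$ and of the derivatives of representable functors is taken from \cite{Malin}.

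\subsection{Conventions}
Categories are $\infty$-categories, and $\C,\D$ are pointed and compactly generated. We write $\Map$ for mapping spaces, $\Hom$ for mapping spectra, and $(-)^\vee$ for the $k$-linear dual. A complex has \emph{finite type} if it is bounded below and its homology groups are finite-dimensional. A spectrum $X$ has \emph{finite type mod $p$} if $X/p$ is bounded below with finite homotopy groups. For a space $Z$ we put $k[Z]=k\otimes\Sigma^\infty_+Z$, with reduced version $\tilde k[Z]$.

Functors out of $\C$ are finitary, and we identify them with their restrictions to the compact objects $\C^\omega$. Limits and colimits in the category $\Poly_n$ of $n$-excisive functors with stable values are computed pointwise on $\C^\omega$. We put $R_c=\Map(c,-)$. For a compact $s\in\Sp(\C)$ we put $\ell_s=\Hom(s,\Sigma^\infty-)$. The derivative $\partial_nF$ is a symmetric multilinear functor on $\Sp(\C)$, so that
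\[D_nF(c)=\partial_nF(\Sigma^\infty c,\dots,\Sigma^\infty c)_{h\Sigma_n}.\]

We use the basic calculus of \cite{Goodwillie} and \cite[Chapter 6]{HA} without comment. In particular, $P_n(F\otimes G)\simeq P_n(P_nF\otimes P_nG)$, and a tensor product of $n+1$ reduced functors has trivial $P_n$. The category $\Sp(\C)^\omega$ is the colimit of $\C^\omega$ along suspension \cite[\S7.3.5]{HA}.

We write $T(X)=(X^{\otimes p})^{tC_p}$, formed in whichever stable symmetric monoidal category contains $X$. This functor is exact and lax symmetric monoidal. We put $t=k^{tC_p}$. As a functor from perfect $k$-modules to $t$-modules, $T$ is symmetric monoidal.

\section{Points of a tensor category}

This section contains no Goodwillie calculus. We express the space of maps between two fiber functors in terms of an $E_\infty$-algebra. We then give two criteria for that algebra to satisfy Mandell's condition on $P^0$. The first is used for Theorem \ref{thm:A} and the second for Theorem \ref{thm:B}.

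\subsection{Mapping spaces of points}
Let $\cP$ be a small stable $k$-linear symmetric monoidal category whose unit has endomorphism ring $k$. A \emph{point} of $\cP$ is an exact $k$-linear symmetric monoidal functor from $\cP$ to complexes of finite type.

The category $\Ind(\cP^{\mathrm{op}})$ consists of the exact functors $\cP\to\Sp$, with Day convolution. Its commutative algebras are the exact lax symmetric monoidal functors. Thus the points form a full subcategory of the cocomplete category
\[\Alg(\cP):=\CAlg(\Ind(\cP^{\mathrm{op}})).\]

Let $y$ be a point. Duality is symmetric monoidal on complexes of finite type. Hence $F\mapsto y(F)^\vee$ extends to a colimit preserving symmetric monoidal functor $\Ind(\cP^{\mathrm{op}})\to\Mod_k$. We write $\cO(x,y)\in\CAlg_k$ for its value on $x\in\Alg(\cP)$. If $x=\colim_n\Hom(A^n,-)$, then
\[\cO(x,y)=\colim_n\,y(A^n)^\vee.\]

\begin{lem}\label{lem:hom}
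There is a natural equivalence $\Map(x,y)\simeq\Map_{\CAlg_k}(\cO(x,y),k)$.
\end{lem}
\begin{proof}
The right adjoint of the functor above sends the algebra $k$ to $F\mapsto y(F)^{\vee\vee}$, which is $y$. The adjunction passes to commutative algebras.
\end{proof}

The cohomology of an $E_\infty$-algebra over $k$ has Frobenius-semilinear Steenrod operations $P^i$ for all $i\in\mathbb Z$ \cite{May}. When $p=2$ we write $P^i$ for $Sq^i$.

\begin{thm}[Mandell {\cite[Main Theorem and Characterization Theorem]{Mandell}}]\label{thm:mandell}
Let $\cO\in\CAlg_k$. Suppose that $H^0\cO=k$, that $H^i\cO=0$ for $i<0$ and $i=1$, that each $H^i\cO$ is finite-dimensional, and that $P^0$ is surjective. Then $Z=\Map_{\CAlg_k}(\cO,k)$ is a simply connected $p$-complete space of finite $p$-type, and $\cO\to C^*(Z;k)$ is an equivalence.
\end{thm}

Mandell asks that $H^i\cO$ be spanned by the fixed points of $P^0$. This holds for every surjective Frobenius-semilinear operator on a finite-dimensional $k$-vector space.

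\subsection{Two criteria for $P^0$}
The Tate diagonal $\Delta:X\to T(X)$ of a bounded below spectrum is a $p$-completion \cite[Theorem III.1.7]{NS}. The same holds when only $X/p$ is bounded below, since $T$ is exact and kills spectra on which $p$ is invertible.

\begin{lem}\label{lem:spherical}
Let $\{W_n\}$ be a commutative coalgebra in pro-spectra, with each $W_n$ of finite type mod $p$. Suppose its $p$-fold comultiplication is represented by equivariant maps $W_{pn}\to W_n^{\otimes p}$. Suppose also that the induced map $W_{pn}\to T(W_n)$ is the projection to $W_n$ followed by a mod $p$ equivalence $\psi_n:W_n\to T(W_n)$. Then $P^0$ is surjective on the cohomology of $\colim_nC^*(W_n;k)$.
\end{lem}
\begin{proof}
Let $\varphi_n=\Delta^{-1}\psi_n$, an automorphism of the $p$-completion of $W_n$. Take a class $a:W_n\to\Sigma^i\mathbb F_p$. Up to a universal unit, $P^0a$ is the $\Sigma^i\mathbb F_p$-component of
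\[W_{pn}\to T(W_n)\xrightarrow{T(a)}T(\Sigma^i\mathbb F_p)\to(\Sigma^{pi}\mathbb F_p)^{tC_p}.\]
Naturality of $\Delta$ gives $T(a)\psi_n=\Delta\circ a\circ\varphi_n$. So $P^0a$ is the image of $\theta\circ a\circ\varphi_n$, where $\theta$ is a self-map of $\Sigma^i\mathbb F_p$ independent of $W$. Such a map is a scalar. For a suspension spectrum both $\varphi$ and $P^0$ are the identity, so $\theta=1$. Thus $P^0a$ is the image of $\varphi_n^*a$, and $\varphi_n^*$ is bijective.
\end{proof}

There is no Tate diagonal over $k$, and operations of negative degree may be nonzero. The Adem relations provide a substitute. The \emph{total power} of $a\in H^*\cO$ is the image of $a^{\otimes p}$ under $T(\cO)\to\cO^{tC_p}$.

\begin{lem}\label{lem:adem}
Let $V\subset H^*\cO$ be a finite-dimensional graded subspace. Suppose that the total power carries a basis of $V$ to a basis of $V\otimes\pi_*t$. Then $P^0$ is bijective on $V$.
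\end{lem}
\begin{proof}
Let $\tau$ be the polynomial generator of $H^*(BC_p)$, and put $z=-\tau^{1-p}$. Work modulo the exterior generator if $p$ is odd. Up to a unit depending on the degree of $a$, the total power of $a$ is $S(z)a$, where $S(z)=\sum_iP^iz^i$. So $V$ is stable under the $P^i$, and $S(z)$ is given on $V$ by an invertible matrix of Laurent polynomials.

The iterated total power is the power operation of the regular $C_p\times C_p$-set. It is therefore symmetric in the two factors. Since $S(z_2)\tau_1=\tau_1(1-z_2/z_1)$, this symmetry reads
\[S(z_2)\,S\Big(\frac{z_1^p}{(z_1-z_2)^{p-1}}\Big)=S(z_1)\,S\Big(\frac{z_2^p}{(z_2-z_1)^{p-1}}\Big).\]
This is the Bullett--Macdonald form of the Adem relations \cite{BM}; see \cite{Steiner} for operations indexed by all integers. On $V$ all sums are finite, so it is an identity of matrices over $k(z_1,z_2)$. Semilinearity twists the coefficients of the second factor on each side by Frobenius, which does not affect orders of poles.

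Suppose $S(z)$ has a pole of order $m>0$ at $z=0$. Along $z_1=0$ the left side has a pole of order $pm$, because $S(z_2)$ is invertible. The right side has a pole of order at most $m$. This is impossible, so $P^i=0$ on $V$ for $i<0$. Hence $S(z)$ is block triangular with respect to degree, with diagonal $P^0$. Its invertibility implies that of $P^0$.
\end{proof}

\section{Points in Goodwillie calculus}

We now regard compact objects of $\C$ as points of a category of polynomial functors. We show that this does not change the $p$-adic Goodwillie tower, and then compare the points coming from two different categories.

\subsection{Analytic categories}

\begin{definition}\label{def:analytic}
The category $\C$ is \emph{analytic} (at $p$) if there are a compact object $c_0$ and a number $\lambda\geq0$ with the following properties.
\begin{enumerate}
\item The object $g=\Sigma^\infty c_0$ generates $\Sp(\C)$, and $E=\Hom(g,g)$ is connective.
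\item For $n\geq1$, the spectrum $a_n=\partial_n(\Sigma^\infty R_{c_0})(g,\dots,g)$ has finite type mod $p$, and $a_n/p$ is $(-\lambda(n-1))$-connective.
\end{enumerate}
\end{definition}

Note that $a_1=E$. We call a compact object $c$ \emph{$r$-connective} if $\ell_g(c)$ is $r$-connective. In that case $\Sigma^\infty c$ is a retract of a finite complex with cells $\Sigma^ig$, $i\geq r$. It follows that
\begin{equation}\label{eq:conn}
D_nk[R_{c_0}](c)\ \text{ has finite type and is }\ (nr-\lambda(n-1))\text{-connective}.
\end{equation}

\begin{ex}\label{ex:analytic}
For pointed spaces take $c_0=S^0$, so that $a_n=0$ for $n>1$. For algebras over a reduced connective operad $O$ in spectra of finite type, take $c_0$ free on the sphere. Derivatives can be computed after composing with the free functor, and the chain rule gives $a_*=\com\circ O$. Spectra are the case of the trivial operad. For nonunital $E_d$-algebras in pointed spaces under smash product, the same method gives $a_n=\Sigma^\infty_+E_d(n)$.
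\end{ex}

\begin{ex}\label{ex:malin}
Suppose that $\Sp(\C)\simeq\Sp$ and that $\partial_n(\Sigma^\infty\Omega^\infty)$ is finite and $(-\rho(n-1))$-connective. Choose $c_0$ so that $\Sigma^\infty c_0$ is a sphere. By \cite[Corollary 3.1.12]{Malin}, $a_n$ is a shift of the dual of a bar construction on $\CoEnd(\Sigma^\infty)$, of length less than $n$. The shift is linear in $n$. So $\C$ is analytic.
\end{ex}

In the next two lemmas, functors take values either in $\Sp$ or in $\Mod_k$. In the second case we tacitly tensor $\ell_s$ and $\Sigma^\infty_+R_c$ with $k$. If $F$ is $n$-excisive, then
\begin{equation}\label{eq:cross}
\Hom(\ell_{s_1}\otimes\dots\otimes\ell_{s_n},F)\simeq\partial_nF(s_1,\dots,s_n).
\end{equation}
To see this, shift so that $s_i=\Sigma^\infty c_i$. The source is then $P_n$ of $\bigotimes_i\Sigma^\infty R_{c_i}$, which corepresents the cross-effect.

\begin{lem}\label{lem:intrinsic}
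A symmetric monoidal equivalence between categories of polynomial functors preserves $\Poly_n$ and commutes with $P_n$.
\end{lem}
\begin{proof}
The constant functors are generated by the unit under colimits and shifts. The reduced functors are those left orthogonal to the constants. By \eqref{eq:cross}, a polynomial $F$ is $n$-excisive if and only if it is right orthogonal to all tensor products of $n+1$ reduced functors. Finally, $P_n$ is left adjoint to the inclusion of $\Poly_n$. Compare \cite[Lemma 4.3.2]{Malin}.
\end{proof}

\begin{lem}\label{lem:compact}
Let $\C$ be analytic. The functors $P_n\Sigma^\infty_+R_c$ are compact generators of $\Poly_n$. Every compact object of $\Poly_n$ has values of finite type mod $p$.
\end{lem}
\begin{proof}
These functors corepresent evaluation, which proves the first claim. By induction on the degree, using the top cross-effect, an $n$-excisive functor vanishing on all finite wedges of $c_0$ is zero. So the functors $P_n((\Sigma^\infty_+R_{c_0})^{\otimes j})$ already generate. Each has a finite filtration by tensor products of layers of $\Sigma^\infty_+R_{c_0}$.
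\end{proof}

The following lemma is a version of Goodwillie's criterion for agreement to order $n$ \cite{Goodwillie}. It does not assume that $\C$ is analytic. Connectivity may be measured by any colimit preserving functor to spectra which is bounded below on compact objects.

\begin{lem}\label{lem:agree}
Let $Z$ be a reduced functor from $\C^\omega$ to pointed spaces. Let $k[Z]\to\lim_nA^n$ be a map to a tower in which $A^n$ is $n$-excisive. Suppose that for $r$-connective $c$ with $r$ large, this map is an equivalence at $c$, and the fiber of $A^n(c)\to A^{n-1}(c)$ is $(nr-\lambda(n-1))$-connective. Then $P_nk[Z]\simeq A^n$, and the values of $\partial_n(\Sigma^\infty Z)/p$ on compact objects are bounded below.
\end{lem}
\begin{proof}
Let $G_n$ be the fiber of $k[Z]\to A^n$. For some constant $b$, it is $((n+1)r-b)$-connective on $r$-connective objects with $r$ large. Goodwillie's construction $T_n$ takes an $n$-dimensional limit of values on objects which are one step more connective. So $T_n^iG_n(c)$ is $((n+1)(r+i)-b-ni)$-connective for large $i$. Therefore $P_nG_n=0$.

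The $n$th cross-effect of $k[Z]$ agrees with that of $G_{n-1}$. So it is $(nr-b')$-connective on $r$-connective arguments, for some constant $b'$. The cross-effect of $\Sigma^\infty Z$ is a retract of a suspension spectrum, so its reduction mod $p$ has the same connectivity as its $k$-homology. The derivative is the colimit of the $nL$-fold desuspensions of the cross-effects at $L$-fold suspensions. The bound passes to this colimit.
\end{proof}

\begin{lem}\label{lem:goodwillie}
Let $G:\C\to\E$ preserve colimits and compact objects. Suppose the unit of its adjunction is a $P_n$-equivalence for all $n$, and the image of $\Sp(\C)$ generates $\Sp(\E)$. Then $P_n\C\to P_n\E$ is an equivalence for all $n$.
\end{lem}
\begin{proof}
The case $n=1$ of the first hypothesis makes $\Sp(\C)\to\Sp(\E)$ fully faithful, so it is an equivalence. By a triangle identity, the counit becomes a $P_n$-equivalence after precomposition with $G$. On derivatives, precomposition with $G$ is precomposition with the equivalence of stabilizations. So the counit is itself a $P_n$-equivalence. Thus $\C\to\E\to P_n\E$ is a strong $n$-excisive approximation of $\C$. These are unique \cite[Definitions 1.2, 1.3 and Theorem 1.7]{Heuts}.
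\end{proof}

\subsection{Objects as points}
Fix an analytic $\C$. Let $\cP(\C)\subset\Poly(\C,\Mod_k)$ be the smallest thick subcategory which is closed under tensor products and contains the compact objects of every $\Poly_n$. By Lemma \ref{lem:compact}, evaluation at a compact object $c$ is a point of $\cP(\C)$. The Yoneda lemma gives
\[\ev_c=\colim_n\Hom(P_nk[R_c],-).\]
Its algebra structure corresponds to the diagonal of $R_c$.

\begin{prop}\label{prop:colimits}
The functor $\ev:\C^\omega\to\Alg(\cP(\C))$ preserves finite colimits.
\end{prop}
\begin{proof}
The point $\ev_0$ is corepresented by the unit, so it is initial. Coproducts of algebras are tensor products. If $F$ is $m$-excisive and $n\geq m$, then
\[\Hom(P_nk[R_c]\otimes P_nk[R_{c'}],F)\simeq\Hom(k[R_c\times R_{c'}],F)\simeq F(c\vee c').\]
So $\ev$ preserves coproducts. A pushout is the realization of its bar construction, and realizations in $\Alg(\cP(\C))$ are computed pointwise. It remains to note that a polynomial functor preserves sifted colimits, because each of its layers does.
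\end{proof}

Since $\cO(\ev_c,\ev_0)=k$, the space $\Map(\ev_c,\ev_0)$ is contractible. The objects $x$ for which $\Map(x,\ev_0)$ is contractible form a pointed subcategory closed under colimits. We form all suspensions and cofibers there.

\begin{lem}\label{lem:frob}
Let $\D$ be analytic, and let $f:\Poly(\C,\Sp)\to\Poly(\D,\Sp)$ be a symmetric monoidal equivalence. Write $f$ also for the induced equivalence on $k$-modules. For every $d\in\D^\omega$, the operation $P^0$ is surjective on $H^*\cO(\ev_{c_0},\ev_d\circ f)$.
\end{lem}
\begin{proof}
Put $A^n=P_n\Sigma^\infty_+R_{c_0}$. The diagonal induces equivariant maps $A^{pn}\to(A^n)^{\otimes p}$. The resulting map $A^{pn}\to T(A^n)$ is the projection followed by the pointwise Tate diagonal. Indeed, the target is $pn$-excisive, so it suffices to compare the two maps on the identity of $c_0$. There they agree because $\Delta$ is natural and is the unit on the sphere.

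The pointwise Tate diagonal $A^n\to T(A^n)$ is a mod $p$ equivalence. The functor $T(A^n)$ is built from the tensor product and from limits and colimits in $\Poly_{pn}$. So $f$ carries it to $T(fA^n)$. By Lemmas \ref{lem:intrinsic} and \ref{lem:compact}, the spectra $W_n=(fA^n)(d)$ have finite type mod $p$. They satisfy the hypotheses of Lemma \ref{lem:spherical}, and $\cO(\ev_{c_0},\ev_d\circ f)=\colim_nC^*(W_n;k)$.
\end{proof}

\begin{prop}\label{prop:compare}
For every $c\in\C^\omega$ and every $n$, the map
\[R_c\to Z_c:=\Map(\ev_c,\ev_{(-)})\]
is a $P_n$-equivalence after restriction to the torsion compact objects.
\end{prop}
\begin{proof}
First take $c=c_0$, and write $R,Z$ for $R_c,Z_c$. Let $c'$ be $r$-connective with $r\geq\lambda+2$. By \eqref{eq:conn}, and Lemma \ref{lem:frob} for the identity functor, $\cO(\ev_{c_0},\ev_{c'})$ satisfies the hypotheses of Theorem \ref{thm:mandell}. Hence the natural map
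\[k[Z]\to\lim_nP_nk[R]\]
is an equivalence at $c'$. Its composite with $k[R]\to k[Z]$ is the canonical map. By Lemma \ref{lem:agree}, $k[R]\to k[Z]$ is a $P_n$-equivalence for every $n$.

The derivatives of $\Sigma^\infty Z$ and of $\Sigma^\infty R$ are bounded below mod $p$, by that lemma and by analyticity respectively. So they agree mod $p$. On torsion objects a multilinear functor takes $p$-power torsion values, so there they agree integrally. Thus $\Sigma^\infty R\to\Sigma^\infty Z$ is a $P_n$-equivalence on torsion objects. The same follows for $R\to Z$ from the formula
\[P_nZ\simeq\mathrm{Tot}\,P_n\big(\Omega^\infty(\Sigma^\infty\Omega^\infty)^\bullet\Sigma^\infty Z\big)\]
of \cite[Proposition B.4]{Heuts}.

By Proposition \ref{prop:colimits}, both $R_c$ and $Z_c$ take finite colimits in $c$ to finite limits. So the cofiber of $\partial_nR_c\to\partial_nZ_c$, restricted to torsion objects, is an exact functor of $\Sigma^\infty c\in\Sp(\C)^\omega$. It vanishes on the generator $g$, hence everywhere.
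\end{proof}

\subsection{Polynomial equivalences}

\begin{prop}\label{prop:core}
Let $\C$ and $\D$ be analytic, and let $f:\Poly(\C,\Mod_k)\to\Poly(\D,\Mod_k)$ be a $k$-linear symmetric monoidal equivalence. Assume that
\begin{enumerate}
\item $f(k\otimes\ell_g)\simeq k\otimes\ell_{g'}$ for a compact generator $g'$ of $\Sp(\D)$, and
\item $P^0$ is surjective on $H^*\cO(\ev_{c_0},\ev_d\circ f)$ for all $d\in\D^\omega$.
\end{enumerate}
Then the $p$-adic Goodwillie towers of $\C$ and $\D$ are equivalent.
\end{prop}
\begin{proof}
By Lemma \ref{lem:intrinsic} we may use $f$ to identify $\cP(\C)$ and $\cP(\D)$ with a single category $\cP$. Write $\ell=k\otimes\ell_g$. Take $j$ large, and choose $d\in\D^\omega$ with $\Sigma^\infty d\simeq\Sigma^jg'$. We will show that
\begin{equation}\label{eq:match}
\ev_{\Sigma^jc_0}\simeq\ev_d\quad\text{in }\Alg(\cP).
\end{equation}

By \eqref{eq:cross} and (1), the $n$th layer of $f(P_nk[R_{c_0}])$ has value $(\Sigma^{nj}k\otimes a_n)_{h\Sigma_n}$ at $d$. Together with (2), this shows that Theorem \ref{thm:mandell} applies to $\cO(\ev_{c_0},\ev_d)$. The space $Z=\Map(\ev_{c_0},\ev_d)$ is thus $(j-1)$-connected. The Hurewicz theorem gives
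\[k\otimes\pi_jZ\cong H_j(Z;k)\cong\pi_j\ev_d(\ell).\]
The last group is free of rank one over $\pi_0\Hom(\ell,\ell)$. We view it as a free right module of rank one over $k\otimes\Lambda$, where $\Lambda=\pi_0E/p$.

A class $z\in\pi_jZ$ is a map $\ev_{\Sigma^jc_0}\to\ev_d$. Its component at $\ell$ is a map of free rank one modules over $\Hom(\ell,\ell)$, sending the generator to the Hurewicz image of $z$. The ring $\Lambda$ is finite, so for large $j$ each of its elements comes from a self-map of $\Sigma^jc_0$. Precomposing with these maps shows that $V=\pi_jZ/p$ is a $\Lambda$-submodule of $H_j(Z;k)$. Since $k\otimes V\cong k\otimes\Lambda$, the Noether--Deuring theorem \cite[\S29]{CR} gives $V\cong\Lambda$. Choose $z$ lifting a generator. Then $z$ is an equivalence at $\ell$, and therefore at each $\ell^{\otimes i}$.

Both points are pro-corepresentable, so $z$ extends to a transformation of the two evaluation functors on all of $\Poly(\C,\Mod_k)$. These preserve colimits in $\Poly_n$, which is generated by the $\ell^{\otimes i}$ with $i\leq n$. So $z$ is an equivalence, and \eqref{eq:match} holds.

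Let $\E\subset\Alg(\cP)$ be the closure under finite colimits of the points given by the torsion compact objects of $\C$ and of $\D$. We obtain functors
\[\Gamma_p\C\longrightarrow\Ind(\E)\longleftarrow\Gamma_p\D\]
preserving colimits and compact objects. Their units are $P_n$-equivalences by Proposition \ref{prop:compare}. Let $M=S^1\cup_pe^2$. The stabilizations of $\Gamma_p\C$ and $\Gamma_p\D$ are generated by $M\wedge\Sigma^jc_0$ and $M\wedge d$, respectively. These two objects have the same image by \eqref{eq:match}. So each stabilization generates that of $\Ind(\E)$. By Lemma \ref{lem:goodwillie}, both functors induce equivalences of Goodwillie towers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The equivalence preserves reduced linear functors by Lemma \ref{lem:intrinsic}. The compact ones are exactly the $\ell_s$, so $\ell_g$ is sent to $\ell_{g'}$ for a compact generator $g'$. Passing to $k$-modules gives hypothesis (1) of Proposition \ref{prop:core}. Lemma \ref{lem:frob} gives hypothesis (2).
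\end{proof}

For the converse direction of Theorem \ref{thm:B} we need the following.

\begin{lem}\label{lem:torsion}
The $p$-adic Goodwillie tower of $\C$ determines the $k$-linear symmetric monoidal category $\Poly(\C,\Mod_k)$.
\end{lem}
\begin{proof}
The tower determines $\Poly(\Gamma_p\C,\Mod_k)$ by \cite[Lemma 1.5]{Heuts}. Restriction
\[\Poly_n(\C,\Mod_k)\to\Poly_n(\Gamma_p\C,\Mod_k)\]
preserves colimits. It is fully faithful on the compact objects $P_nk[R_c]$ with $c$ torsion, and sends them to compact generators. It is also conservative. Indeed, since $p=0$ in $k$, the value of a multilinear functor on $(s_1,\dots,s_m)$ is a retract of its value on $(s_1/p,\dots,s_m/p)$. Hence restriction is an equivalence.
\end{proof}

\section{Classification of differentially $1$-semiadditive categories}

We first show that the polynomial functors of such a category are governed by a single operad. We then explain what perfectness says about the functor $T$. Finally we construct a category from each perfect operad.

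\subsection{The operad of a differentially $1$-semiadditive category}

\begin{definition}\label{def:dsa}
The category $\C$ is \emph{differentially $1$-semiadditive at $p$} if it is analytic, $k\otimes E\simeq k$, and each $k\otimes a_n$ is $\Sigma_n$-finite. We then put $u=k\otimes\ell_g$ and $K_\C=\CoEnd(u)$, so that $K_\C(n)=\Hom(u,u^{\otimes n})$.
\end{definition}

Since $k\otimes E\simeq k$, the $n$-homogeneous functors to $\Mod_k$ are the functors $(N\otimes u^{\otimes n})_{h\Sigma_n}$ for $k[\Sigma_n]$-complexes $N$. Another choice of $c_0$ changes $u$ by a shift, and $K_\C$ by an operadic suspension. The stabilization of $\Gamma_p\C$ is the category of $p$-complete spectra.

\begin{ex}\label{ex:dsa}
Pointed spaces and $E_d$-algebras in pointed spaces, for $d<\infty$, satisfy the definition by Example \ref{ex:analytic}. So does any category as in Example \ref{ex:malin} which is differentially $1$-semiadditive in the sense of \cite[Definition 4.2.8]{Malin}. Indeed, for $N=k\otimes a_n$ that definition gives $(N^\vee\otimes N)^{t\Sigma_n}=0$. So the identity of $N$ vanishes in the stable module category, and $N$ is $\Sigma_n$-finite.
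\end{ex}

For a reduced operad $K$ in $\Mod_k$, let $\cP_K$ be the idempotent complete stable $k$-linear symmetric monoidal category freely generated by a $K$-coalgebra $u$. It is the thick closure of the opposite of the envelope of $K$. Thus
\begin{equation}\label{eq:env}
\Hom(u^{\otimes m},u^{\otimes n})\simeq\bigoplus_{n\twoheadrightarrow m}K(n_1)\otimes\dots\otimes K(n_m).
\end{equation}
Its points are the $K$-coalgebras of finite type, and $\Ind(\cP_K^{\mathrm{op}})$ is the category of right $K$-modules. Let $\cP_{\leq n}$ be the thick subcategory generated by the $u^{\otimes j}$ with $j\leq n$.

\begin{prop}\label{prop:structure}
Let $\C$ be differentially $1$-semiadditive at $p$, and put $K=K_\C$. Each $K(n)$ has finite-dimensional homology. The coalgebra $u$ induces equivalences
\[\cP_K\simeq\cP(\C)\qquad\text{and}\qquad\Ind(\cP_{\leq n})\simeq\Poly_n(\C,\Mod_k).\]
In particular, $K$ determines the symmetric monoidal category $\Poly(\C,\Mod_k)$.
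\end{prop}
\begin{proof}
The $u^{\otimes j}$ with $j\leq n$ generate $\Poly_n$. We show they are compact, by descending induction on $j$. For $j\geq1$, the compact object $P_n(\tilde k[R_{c_0}]^{\otimes j})$ has bottom layer $u^{\otimes j}$. By $\Sigma$-finiteness, its other layers lie in the thick subcategory generated by the $u^{\otimes i}$ with $j<i\leq n$. So $u^{\otimes j}$ is compact. The unit $k[R_0]$ is compact as well.

In particular, $u$ lies in the thick subcategory generated by the $P_nk[R_c]$. Since $\Hom(P_nk[R_c],u^{\otimes n})=u(c)^{\otimes n}$ has finite-dimensional homology, so does $K(n)$.

It remains to verify \eqref{eq:env} in $\Poly(\C,\Mod_k)$; compare \cite[Proposition 3.1.9]{Malin}. Put $Q=u\circ\Omega^\infty$. The stabilization adjunction and the universal property of the multilinearized cross-effect give
\[\Hom(u^{\otimes m},u^{\otimes n})\simeq\big(\partial_n(Q^{\otimes m})(g,\dots,g)\big)^\vee.\]
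The Leibniz rule writes $\partial_n(Q^{\otimes m})$ as the sum, over surjections $n\twoheadrightarrow m$, of the products $\partial_{n_1}Q\otimes\dots\otimes\partial_{n_m}Q$. The factors have duals $K(n_i)$, so they are dualizable. This gives \eqref{eq:env}.
\end{proof}

In particular, $\Sigma$-finiteness holds for the derivatives of every $k[R_c]$, as in Malin's definition.

\subsection{Perfect operads}
Let $K$ be a reduced operad whose terms have finite-dimensional homology, and suppose we are given $\epsilon:K\to\com$ as in Definition \ref{def:perfect}(2). We regard $\epsilon$ as a $K$-coalgebra structure on $k$, and hence as a point of $\cP_K$.

As a right module, $\epsilon$ is $\com$. Its cellular filtration has a free module on $M(n)=B(\com,K,1)(n)$ as $n$th quotient. The $M(n)$ are $\Sigma_n$-finite, so the stages of this filtration are compact. Hence $\epsilon$ is corepresented on $\cP_{\leq n}$ by an object $A^n\in\cP_{\leq n}$, and there are fiber sequences
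\begin{equation}\label{eq:layers}
(M(n)^\vee\otimes u^{\otimes n})_{h\Sigma_n}\to A^n\to A^{n-1}.
\end{equation}

Call a $K$-coalgebra $y$, on a complex $Y$ with finite-dimensional homology, \emph{perfect} if $K(p)\otimes Y\to Y^{\otimes p}$ is a Tate equivalence. The Tate constructions of both sides are exact in $Y$. So perfect coalgebras are closed under finite colimits and retracts.

The group $C_p$ acts freely on the nontrivial proper partitions of $p$ letters. So, modulo $C_p$-finite complexes, $M(p)$ is the cofiber of $K(p)\to k$. Hence $\epsilon$ is a perfect coalgebra. Let $\delta\in\pi_0K(p)^{tC_p}$ be the class mapping to $1$.

We form $T$ in $\Ind(\cP_K)$, so that $\Hom(G,TF)=\Hom(G,F^{\otimes p})^{tC_p}$ for $F,G\in\cP_K$. Each $TF$ is a $t$-module, and $\delta$ is a map $u\to Tu$. Points extend to $\Ind(\cP_K)$ by colimits. There are natural maps
\[y(TF)\to T(yF)\qquad\text{and}\qquad\gamma:T\Hom(G,F)\to\Hom_t(TG,TF),\]
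and all four terms are exact in $F$ and $G$.

\begin{lem}\label{lem:T}
The maps $\alpha_S$ are all Tate equivalences if and only if the maps $\delta^{\otimes S}:u^{\otimes S}\otimes t\to T(u^{\otimes S})$ are all equivalences. Assume this holds.
\begin{enumerate}
\item If $y$ is a perfect coalgebra, then $y(TF)\simeq T(yF)$ for all $F\in\cP_K$.
\item The maps $\beta_S$ are all Tate equivalences if and only if $\gamma$ is always an equivalence.
\item Let $x$ be a perfect coalgebra, corepresented on $\cP_{\leq n}$ by $A\in\cP_{\leq n}$ with universal element $\iota$. Let $\sigma:A\otimes t\to TA$ classify $\iota^{\otimes p}\in T(xA)\simeq x(TA)$. Then $\sigma$ is an equivalence if and only if $\gamma$ is an equivalence for $G=A$ and all $F\in\cP_{\leq n}$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply \eqref{eq:env} to $\Hom(u^{\otimes m},u^{\otimes S\times C_p})$. Surjections which are not $C_p$-invariant are permuted freely, so they do not contribute to the Tate construction. The invariant ones are the surjections $S\to m$. On the corresponding summand, $\Hom(u^{\otimes m},\delta^{\otimes S})$ is the Tate construction of a tensor product of maps $\alpha$. A tensor product of Tate equivalences is a Tate equivalence, and the case $m=1$ recovers $\alpha_S$. This proves the first claim.

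It follows that the $TF$ with $F\in\cP_{\leq n}$ generate the same thick subcategory of $t$-modules as the $F\otimes t$. Call it $\cP_{t,\leq n}$.

For (1) it suffices to take $F=u^{\otimes S}$. The map is then a tensor power of $Y\otimes t\to T(Y)$, which is an equivalence since $y$ is perfect.

For (2) it suffices to take $G=u^{\otimes m}$ and $F=u^{\otimes S}$. Identify $TG$ with $G\otimes t$ and use the same decomposition. On each summand, $\gamma$ is the Tate construction of a tensor product of maps $\beta$.

For (3), note that $A\otimes t$ corepresents $x$ on $\cP_{t,\leq n}$. The composite
\[T(xF)=T\Hom(A,F)\xrightarrow{\gamma}\Hom_t(TA,TF)\xrightarrow{\sigma^*}x(TF)\simeq T(xF)\]
is the identity. So $\gamma$ is an equivalence exactly when $\sigma^*$ is. The objects $TF$ generate $\cP_{t,\leq n}$, which contains the source and target of $\sigma$.
\end{proof}

\begin{prop}\label{prop:P0}
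If $K$ is a perfect operad and $y$ is a perfect $K$-coalgebra, then $P^0$ is bijective on $H^*\cO(\epsilon,y)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:T}, $\sigma:A^n\otimes t\to TA^n$ is an equivalence, and so is
\begin{equation}\label{eq:smith}
y(A^n)\otimes t\to T(yA^n).
\end{equation}
The comultiplication $A^{pn}\to(A^n)^{\otimes p}$ also classifies $\iota^{\otimes p}$. So the induced map $A^{pn}\to TA^n$ is the projection followed by $\sigma$. Hence the $t$-linear dual of \eqref{eq:smith} is compatible with the total power of $\cO(\epsilon,y)=\colim_ny(A^n)^\vee$.

Let $V_n$ be the image of $H^*(y(A^n)^\vee)$ in $H^*\cO(\epsilon,y)$. It is finite-dimensional. The total powers of a basis of $V_n$ span $V_n\otimes\pi_*t$, so they form a basis. By Lemma \ref{lem:adem}, $P^0$ is bijective on $V_n$. The $V_n$ exhaust the cohomology.
\end{proof}

\begin{prop}\label{prop:necessary}
If $\C$ is differentially $1$-semiadditive at $p$, then $K_\C$ is a perfect operad, and each $\ev_c$ is a perfect coalgebra.
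\end{prop}
\begin{proof}
Take $\epsilon=\ev_{c_0}$. It is corepresented on $\cP_{\leq n}$ by $P_nk[R_{c_0}]$, so $M(n)^\vee\simeq k\otimes a_n$. This gives condition (2) of Definition \ref{def:perfect}, and shows that $\ev_{c_0}$ is perfect. The obstruction to perfectness of $\ev_c$ is an exact functor of $\Sigma^\infty c$ vanishing on $g$. So every $\ev_c$ is perfect.

Each object of $\cP(\C)$ is compact in every $\Poly_N$ containing it. So $TF$ is computed pointwise on $\C^\omega$. Since $T$ is symmetric monoidal on perfect $k$-modules, $\delta^{\otimes S}$ is a pointwise equivalence. By Lemma \ref{lem:T}, the $\alpha_S$ are Tate equivalences.

Now let $A=P_nk[R_c]=k\otimes W$, where $W=P_n\Sigma^\infty_+R_c$. The map $\sigma:t\otimes W\to T(k\otimes W)$ is induced by the Tate diagonal of $W$, as both maps send $\iota$ to $\iota^{\otimes p}$. The values of $W$ are bounded below mod $p$ by Lemma \ref{lem:compact}. They have finite-dimensional homology because $A\in\cP_{\leq n}$. So they are $p$-adically finite. By exactness and the case of the sphere, $\sigma$ is an equivalence.

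These objects $A$ generate $\cP_{\leq n}$. By Lemma \ref{lem:T}(3), $\gamma$ is always an equivalence. By Lemma \ref{lem:T}(2), the $\beta_S$ are Tate equivalences.
\end{proof}

\subsection{Realization and uniqueness}

\begin{prop}\label{prop:realize}
Every perfect operad $K$ is equivalent, up to suspension, to $K_\C$ for some $\C$ which is differentially $1$-semiadditive at $p$.
\end{prop}
\begin{proof}
Choose $\epsilon$ as in Definition \ref{def:perfect}. Let $\E$ be the closure of $\epsilon$ under finite colimits and retracts in $K$-coalgebras, and put $\C=\Ind(\E)$. Every object of $\E$ is a perfect coalgebra. The underlying complex defines a linear functor $U:\C\to\Mod_k$, which we use to measure connectivity. There is an exact symmetric monoidal functor
\[e:\cP_K\to\Poly(\C,\Mod_k),\qquad e(F)(y)=y(F),\]
with $e(u)=U$.

Put $c_0=\epsilon$. Let $y\in\E$ be $r$-connective with $r\geq\lambda+2$. By \eqref{eq:layers}, the $n$th layer of the tower $\{y(A^n)\}$ is $(nr-\lambda(n-1))$-connective of finite type. By Proposition \ref{prop:P0}, Theorem \ref{thm:mandell} applies to $\cO(\epsilon,y)$. So $R_{c_0}(y)$ is an $(r-1)$-connected space, and
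\[k[R_{c_0}](y)\simeq\lim_ny(A^n).\]
Lemma \ref{lem:agree} now gives $P_nk[R_{c_0}]\simeq e(A^n)$, and shows that $a_n/p$ is bounded below. Comparing layers gives $k\otimes a_n\simeq M(n)^\vee$.

The object $g=\Sigma^\infty c_0$ generates $\Sp(\C)$. Its endomorphism ring $E$ is connective, because $R_{c_0}(\Sigma^jc_0)$ is $(j-1)$-connected for large $j$. Also $k\otimes E\simeq M(1)^\vee\simeq k$. Thus $\C$ is differentially $1$-semiadditive at $p$, and $k\otimes\ell_g\simeq U$.

The functor $e$ induces an operad map $K\to K_\C$. We show by induction on $n$ that it is an equivalence in arity $n$. Both categories satisfy \eqref{eq:env}, so by induction $e$ is an equivalence on $\Hom(u^{\otimes j},u^{\otimes n})$ for $j\neq1$. It is an equivalence on $\Hom(A^n,u^{\otimes n})$, since both sides are $\epsilon(u^{\otimes n})$ by the Yoneda lemma. By \eqref{eq:layers}, $A^n$ is built from one copy of $u$ together with objects of the thick subcategory generated by the $u^{\otimes j}$ with $j\neq1$. So $e$ is an equivalence on $\Hom(u,u^{\otimes n})$.
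\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]\leavevmode
\begin{itemize}
\item \emph{The assignment is well defined.} The operad $K_\C$ is perfect by Proposition \ref{prop:necessary}. By Lemma \ref{lem:torsion}, an equivalence of $p$-adic towers gives a $k$-linear symmetric monoidal equivalence $\Poly(\C,\Mod_k)\simeq\Poly(\D,\Mod_k)$. It restricts to an equivalence on reduced linear functors, and these form a copy of $\Mod_k$. So it sends $u_\C$ to a shift of $u_\D$. Hence $K_\C$ and $K_\D$ agree up to suspension.
\item \emph{It is injective.} Suppose $K_\C$ and $K_\D$ agree up to suspension. Proposition \ref{prop:structure} gives a $k$-linear symmetric monoidal equivalence $f$ of polynomial functors which sends $u_\C$ to a shift of $u_\D$. This is hypothesis (1) of Proposition \ref{prop:core}. Perfectness of a coalgebra is unaffected by shifting $u$. So each $\ev_d\circ f$ is a perfect $K_\C$-coalgebra, by Proposition \ref{prop:necessary} for $\D$. Hypothesis (2) then follows from Proposition \ref{prop:P0}.
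\item \emph{It is surjective.} This is Proposition \ref{prop:realize}.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Examples \ref{ex:malin} and \ref{ex:dsa}, both categories are differentially $1$-semiadditive at $p$. The derivatives of $\Sigma^\infty\Omega^\infty$ are finite, so $K_\C$ is a suspension of $k\otimes\CoEnd(\Sigma^\infty)$. The operad $\CoEnd(\Sigma^\infty)$ is Koszul dual to $\partial_*\Id_\C$, by \cite[Proposition 3.2.2]{Malin} together with the product rule of Blans--Blom \cite{BB}. On reduced levelwise finite operads, Koszul duality is an involution which commutes with $k\otimes-$ and reverses suspension. Now apply Theorem \ref{thm:B}.
\end{proof}

The equivalences constructed here are obtained separately at each prime, and they depend on the choice of a generator in the proof of Proposition \ref{prop:core}. We do not know when they can be assembled.

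\begin{question}
Suppose two differentially $1$-semiadditive categories with stabilization $\Sp$ have equivalent operads $\partial_*\Id$. Are their integral Goodwillie towers equivalent?
\end{question}

\begin{thebibliography}{99}
\bibitem{AC} G.~Arone and M.~Ching, \emph{A classification of Taylor towers of functors of spaces and spectra}, Adv. Math. 272 (2015), 471--552.
\bibitem{BB} M.~Blans and T.~Blom, \emph{The product rule in Goodwillie calculus}, arXiv:2608.25682.
\bibitem{BM} S.~R.~Bullett and I.~G.~Macdonald, \emph{On the Adem relations}, Topology 21 (1982), 329--332.
\bibitem{CR} C.~W.~Curtis and I.~Reiner, \emph{Representation theory of finite groups and associative algebras}, Interscience, 1962.
\bibitem{DM} P.~Deligne and J.~S.~Milne, \emph{Tannakian categories}, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem{Goodwillie} T.~G.~Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.
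\bibitem{Heuts} G.~Heuts, \emph{Goodwillie approximations to higher categories}, Mem. Amer. Math. Soc. 272 (2021).
\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem{Malin} C.~Malin, \emph{Unstable $1$-semiadditivity as classifying Goodwillie towers}, arXiv preprint, 2025.
\bibitem{Mandell} M.~A.~Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001), 43--94.
\bibitem{May} J.~P.~May, \emph{A general algebraic approach to Steenrod operations}, in Lecture Notes in Math. 168, Springer, 1970.
\bibitem{Nikolaus} T.~Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic Frobenius}, arXiv:2611.33372.
\bibitem{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.
\bibitem{Steiner} R.~Steiner, \emph{Homology operations and power series}, Glasgow Math. J. 24 (1983), 161--168.
\bibitem{Yuan} A.~Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023), 107--175.
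\end{thebibliography}

\end{document}
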